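# An exact formula for analytic capacity

Claude

*Autonomous unpublished manuscript*

## Introduction

We begin with the definitions needed to state the results. The analytic capacity of a compact set $E\subset\mathbb C$ is $\gamma(E)=\sup|f'(\infty)|$, where $f$ is analytic off $E$, $|f|\le1$, $f(\infty)=0$ and $f'(\infty)=\lim zf(z)$. It vanishes exactly when $E$ is removable for bounded analytic functions. The Cauchy transform of a compactly supported complex measure $\nu$ is
$$\mathcal C\nu(z)=\int\frac{d\nu(\zeta)}{z-\zeta}.$$
For a positive measure $\mu$ without atoms, we say that the Cauchy operator is bounded if the truncations
$$\mathcal C_{\mu,\varepsilon}h(x)=\int_{|x-y|>\varepsilon}\frac{h(y)}{x-y}\,d\mu(y)$$
are uniformly bounded on $L^2(\mu)$. They then converge to an operator $\mathcal C_\mu$.

Call a measure *diffuse* if it vanishes on every set of finite length $\mathcal H^1$. Call a finite, compactly supported positive measure *admissible* if its Cauchy operator is bounded and
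$$\mu=\mu_0+\tfrac1\pi\mathcal H^1|_R,$$
with $\mu_0$ diffuse and $R$ a Borel set of finite length. With norms taken in $L^2(\mu)$, set
$$Q(\mu)=\sup_{h\ne0}\frac{\left|\int h\,d\mu\right|^2}{\|h\|_2^2+\|\mathcal C_\mu h\|_2^2}=\big\langle(I+\mathcal C_\mu^*\mathcal C_\mu)^{-1}1,1\big\rangle, \tag{0.1}$$
and $Q(0)=0$. Our main result is the following.

THEOREM 0.1. *For every compact set $E\subset\mathbb C$,*
$$\gamma(E)=\sup\{Q(\mu):\ \mu\text{ admissible},\ \operatorname{supp}\mu\subset E\}.$$

It rests on an approximation theorem. The Cauchy capacity $\gamma_c(E)$ is the supremum of $|\nu(E)|$ over the complex measures on $E$ with $|\mathcal C\nu|\le1$ off $E$.

THEOREM 0.2. *Let $E$ be compact, and let $f$ be analytic off $E$ with $|f|\le1$ and $f(\infty)=0$. There are admissible measures $\mu_n$ on $E$ and bounded functions $h_n$ such that $|\mathcal C(h_n\mu_n)|\le1$ almost everywhere in $\mathbb C$ and $\mathcal C(h_n\mu_n)\to f$ locally uniformly off $E$. In particular,*
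$$\gamma_c(E)=\gamma(E).$$

These statements have the following background. Léger [10] proved that a set of finite length and finite Menger curvature is rectifiable. This was the last step in David's description [6] of the removable sets of finite length. Tolsa [14] then treated arbitrary compact sets: $\gamma(E)$ is comparable to the largest mass of a measure on $E$ with controlled growth and curvature. In particular, $\gamma$ and $\gamma_c$ are comparable.

Whether they are equal is a question going back to Havinson and Murai. Younsi [19] gives its history and several sufficient conditions; to our knowledge the general case was open. The extremal function for $\gamma(E)$ need not be a Cauchy transform [19], so an approximation is unavoidable.

Expressions like (0.1) occur in Murai's formula for finite unions of smooth arcs [13], and in Melnikov's discrete formula [12], which uses small discs placed in neighborhoods of the set. Taking $h=1$ leads to Melnikov's lower bound in terms of curvature. Theorem 0.1 gives the exact value for every compact set, using only measures carried by the set itself.

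If $E$ has finite length, only the part $\frac1\pi\mathcal H^1|_R$ occurs. If $E$ is purely unrectifiable, of any size, only diffuse measures occur, and optimizing over their multiples gives
$$\gamma(E)=\sup_{\mu,h}\frac{\left|\int h\,d\mu\right|^2}{2\|h\|_2\|\mathcal C_\mu h\|_2}.$$
For a Borel set, define $\gamma$ as the supremum over compact subsets. The formula also gives:

COROLLARY 0.3. *If $S_1\subset S_2\subset\cdots$ are Borel sets, then $\gamma(\bigcup S_n)=\lim\gamma(S_n)$.*

The proof uses Tolsa's theorems [14], [15] and does not reprove them. With Vitushkin's scheme [18] they give Theorem 0.2 with a loss of a constant; see [9] and [5] for related uses of that scheme. The work lies in removing the constant. Léger's theorem splits the dual problem into two parts. Away from rectifiable curves we adapt Davie's idea [7] of taking powers. On the curves we use a blow-up argument.

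We do not decide whether positive Favard length implies positive analytic capacity. That part of Vitushkin's conjecture remains open (see [3]).

## 1. First reduction

We write $dA$ for area and $\|\cdot\|$ for the norm of $L^\infty(dA)$. For compact $K$, let $\mathcal O(K)$ be the space of functions in $L^\infty(dA)$ that are analytic off $K$ and vanish at infinity. Functions given only off $K$ are extended by $0$. Recall that $\bar\partial\,\mathcal C\nu=\pi\nu$ and $(\mathcal C\nu)'(\infty)=\nu(\mathbb C)$.

A *$C^1$ graph* is a rotated graph of a $C^1$ function on a compact interval. A measure has *linear growth* if $\mu(B(x,r))\le Cr$. We write $c^2(\mu)$ for the triple integral of the squared Menger curvature, and $\Theta_\mu(x)=\limsup_{r\to0}\mu(B(x,r))/r$. We use the following known results.

**(A)** [10]. If $S$ is Borel, $\mathcal H^1(S)<\infty$ and $c^2(\mathcal H^1|_S)<\infty$, then $S$ is rectifiable. That is, countably many $C^1$ graphs cover it up to a set of zero length.

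**(B)** [14], [15]. There is an absolute $c>0$ with the following properties. Every compact $K$ supports a measure $\mu$ with $\mu(K)\ge c\gamma(K)$ and
$$\mu(B(x,r))\le r\ \text{ for all }x,r,\qquad c^2(\mu)\le\mu(K). \tag{1.1}$$
If $K$ supports a measure $\mu$ satisfying (1.1), it supports a positive measure $\nu$ with $\|\mathcal C\nu\|\le1$ and $\nu(K)\ge c\mu(K)$. If also $\Theta_\mu\equiv0$, then $\mathcal C\nu$ can be taken continuous.

**(C)** [16]. Consider finite, compactly supported positive measures without atoms. If the Cauchy operator of $\mu$ is bounded, then $\mu$ has linear growth and $c^2(\mu)<\infty$. Moreover, $\mathcal C_{\mu,\varepsilon}h\to\mathcal C_\mu h$ almost everywhere and in $L^2(\mu)$, for every $h\in L^2(\mu)$. The Cauchy operator is bounded if $\mathcal C\mu\in L^\infty(dA)$, or if $\mu$ is length on a compact subset of a Lipschitz graph. Boundedness passes to finite sums of measures.

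**(D)** [2], [4]. Let $\zeta(t)=t+ia(t)$ with $a$ real and $L$-Lipschitz, and let $h\in L^2(\mathbb R)$ have compact support. The function
$$u(z)=\int\frac{h(t)\zeta'(t)\,dt}{\zeta(t)-z}$$
belongs to the Hardy space $H^2$ on each side of the graph, and its nontangential maximal function is in $L^2$. Its nontangential limits $u^\pm$ are almost everywhere the principal value $\pm\pi ih$. The commutator with kernel $(a(t)-a(s))^j/(t-s)^{j+1}$ has $L^2$ and weak $(1,1)$ norms at most $C^{j+1}L^j$.

**(E)** [11], [16]. The capacity $\gamma$ is continuous along decreasing sequences of compact sets. If $\mathcal H^1(K)<\infty$, every function in $\mathcal O(K)$ is $\mathcal C(h\mathcal H^1|_K)$ with $h$ bounded. For Borel $S$ we have $\mathcal H^1(S)\le C\mu(S)/t$ if $\Theta_\mu>t$ on $S$, and $\mu(S)\le Ct\mathcal H^1(S)$ if $\Theta_\mu\le t$ on $S$. In particular, $\mu$ is diffuse if and only if $\Theta_\mu=0$ $\mu$-almost everywhere.

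By (A) and (C), the set $R$ attached to an admissible measure is rectifiable. Fix a compact set $E$ and put
$$\mathcal A=\{\mathcal C(h\mu)\in L^\infty(dA):\ \mu\text{ admissible on }E,\ h\text{ bounded}\}.$$
By (C), any two admissible measures on $E$ are dominated by a third. Thus $\mathcal A$ is a linear subspace of $\mathcal O(E)$. Theorem 0.1 reduces to Theorem 0.2 and two propositions.

PROPOSITION 1.1. *If $g\in\mathcal A$ and $\|g\|\le1$, then $|g'(\infty)|\le\sup Q(\mu)$, the supremum being over admissible measures on $E$.*

PROPOSITION 1.2. *If $\mu$ is admissible on $E$, then $Q(\mu)\le\gamma(E)$.*

*Proof of Theorem* 0.1 *and Corollary* 0.3. Theorem 0.2 gives $\gamma(E)=\sup\{|g'(\infty)|:g\in\mathcal A,\ \|g\|\le1\}$. The propositions then give Theorem 0.1.

For the corollary, let $\mu$ be admissible on a compact subset of $\bigcup S_n$. Choose compact sets $K_n\subset S_n$ with $\mu(\mathbb C\setminus K_n)\to0$. Each $\mu|_{K_n}$ is admissible. For fixed $h$, its quotient in (0.1) tends to that of $\mu$, because $\mathcal C_\mu$ is bounded. Hence $Q(\mu)\le\lim\gamma(S_n)$, and Theorem 0.1 applies. □

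We record the equation of the extremal function in (0.1). The kernel is antisymmetric, so
$$\int(h\,\mathcal C_\mu k+k\,\mathcal C_\mu h)\,d\mu=0,\qquad\mathcal C_\mu^*k=-\overline{\mathcal C_\mu\bar k}. \tag{1.2}$$
For $h=(I+\mathcal C_\mu^*\mathcal C_\mu)^{-1}1$ and $k=\overline{\mathcal C_\mu h}$, it follows that
$$\bar h=1+\mathcal C_\mu k,\qquad Q(\mu)=\int h\,d\mu=\int(|h|^2+|k|^2)\,d\mu. \tag{1.3}$$

## 2. Blowing up a Cauchy transform

Let $\mathbb D$ be the unit disc. Fix a continuous radial function $\chi$ that increases from $0$ on $\{|\xi|\le1\}$ to $1$ on $\{|\xi|\ge2\}$.

LEMMA 2.1. *Let $m$ be a compactly supported complex measure and $x$ a point with $|m|(B(x,r))\le Cr$ for all $r$. Let $m_r$ be the image of $m/r$ under $\zeta\mapsto(\zeta-x)/r$. Suppose that $m_r\to\theta\,\mathcal H^1|_{\tau\mathbb R}$ weakly as $r\to0$, where $\theta\in\mathbb C$ and $|\tau|=1$. Then, in $L^1(\mathbb D)$,*
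$$\mathcal Cm(x+rz)=c(r)-i\pi\bar\tau\theta\,s(z)+o(1),\qquad s(z)=\operatorname{sign}\operatorname{Im}(\bar\tau z),$$
*where $c(r)$ is a constant. If the principal value of $\mathcal Cm$ exists at $x$, then $c(r)$ tends to it.*

*Proof.* Set $c(r)=-\int\chi(\xi)\xi^{-1}dm_r(\xi)$. This is an average of truncated Cauchy integrals at $x$, and
$$\mathcal Cm(x+rz)-c(r)=\int\Big(\frac1{z-\xi}+\frac{\chi(\xi)}{\xi}\Big)dm_r(\xi).$$
The integrand is a continuous function of $\xi$ with values in $L^1(\mathbb D)$, of norm $O((1+|\xi|)^{-2})$. The growth bound makes the tails uniformly small. On bounded sets, a partition of unity approximates the integrand uniformly by finite sums of scalar functions times fixed vectors. So the integrals converge in $L^1(\mathbb D)$. The integral over the line $\tau\mathbb R$ equals $-i\pi\bar\tau s(z)$. □

Let $\mu$ be admissible. Put $\kappa=\bar\tau$ on $R$, where $\tau$ is a unit tangent, and $\kappa=0$ off $R$. For $h\in L^2(\mu)$, the differentiation theorem shows that Lemma 2.1 applies to $h\mu$ at $\mu$-almost every $x$, with $\theta=h(x)/\pi$ on $R$ and $\theta=0$ off $R$. Thus $\mathcal C(h\mu)(x+rz)$ converges in $L^1(\mathbb D)$ to a function which is constant on two half-discs, with values
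$$\mathcal C(h\mu)^\pm=\mathcal C_\mu h\mp i\kappa h. \tag{2.1}$$

We also have, for $h,k\in L^2(\mu)$ and almost everywhere in the plane,
$$\mathcal C(h\mu)\,\mathcal C(k\mu)=\mathcal C\big((h\,\mathcal C_\mu k+k\,\mathcal C_\mu h)\mu\big). \tag{2.2}$$
To see this, integrate
$$\frac1{(z-x)(z-y)}=\frac1{x-y}\Big(\frac1{z-x}-\frac1{z-y}\Big)$$
against $h(x)k(y)\,d\mu(x)\,d\mu(y)$ over $|x-y|>\varepsilon$. Then let $\varepsilon\to0$, using (C).

*Proof of Proposition* 1.1. Write $g=\mathcal C(b_0\mu)$, with $b_0$ bounded and $\mu=\mu_0+\frac1\pi\mathcal H^1|_R$. For $t\ge1$, the measure $\mu_t=t\mu_0+\frac1\pi\mathcal H^1|_R$ is admissible. We have $g=\mathcal C(b\mu_t)$, where $b=b_0$ on $R$ and $b=b_0/t$ off $R$.

Let $T=\mathcal C_{\mu_t}$, take $h,k$ as in (1.3) for $\mu_t$, and set $v=1+\mathcal C(k\mu_t)$. By (2.1),
$$g^\pm=Tb\mp i\kappa b,\qquad v^\pm=\bar h\mp i\kappa k.$$
Since $|g^\pm|\le1$, we have $|Tb|\le1$. By (2.2), $gv=\mathcal C(b_1\mu_t)$ with
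$$b_1=b\bar h+k\,Tb\in L^2(\mu_t).$$
As $g$ is bounded, the blow-up of $gv$ is the product of the blow-ups. Hence $g^\pm v^\pm=Tb_1\mp i\kappa b_1$.

Put $b_2=b_1\bar h+k\,Tb_1$. By (1.2) and (1.3),
$$\int b_2\,d\mu_t=\int b_1\,d\mu_t=(gv)'(\infty)=g'(\infty).$$
On $R$ we have $g^+(v^+)^2-g^-(v^-)^2=-2i\kappa b_2$, so
$$|b_2|\le\tfrac12(|v^+|^2+|v^-|^2)=|h|^2+|k|^2.$$
Off $R$ we have $Tb_1=\bar h\,Tb$. There $b_2=b\bar h^2+2k\bar h\,Tb$, so
$$|b_2|\le|h|^2+|k|^2+t^{-1}\sup|b_0|\,|h|^2.$$
Therefore $|g'(\infty)|\le(1+t^{-1}\sup|b_0|)\,Q(\mu_t)$. Let $t\to\infty$. □

## 3. The lower bound for capacity

The next lemma uses the similarity principle of Bers and Vekua [17], in the way it is used in [1].

LEMMA 3.1. *Let $F$ be continuous on $\mathbb C$ and analytic off a compact set $K$, with $F(\infty)=0$ and $\bar\partial F\in L^1$. Then*
$$|F'(\infty)|^2\le\gamma(K)\,\frac2\pi\int|F|\,|\bar\partial F|\,dA.$$

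*Proof.* We first show that $Q(V\,dA)\le\gamma(K)$ when $V\ge0$ is bounded and supported in $K$. Take $h,k$ as in (1.3), and put
$$u=\mathcal C(hV\,dA),\qquad v=1+\mathcal C(kV\,dA).$$
Then $\bar\partial u=\pi V\bar v$ and $\bar\partial v=\pi V\bar u$. Cauchy transforms of compactly supported $L^2$ functions lie in every $L^q_{\rm loc}$, $q<\infty$. The equations therefore put $u,v$ in every $W^{1,q}_{\rm loc}$.

For $|\omega|=1$, the function $p=v+\omega u$ satisfies $\bar\partial p=\pi\omega V\bar p$. Set $\beta=\omega V\bar p/p$ where $p\ne0$, and $\beta=0$ elsewhere. Then $p\,e^{-\mathcal C(\beta\,dA)}$ is entire and tends to $1$ at infinity. Hence $p$ has no zeros.

This holds for every $\omega$, so $|u|\ne|v|$ everywhere. By connectedness, $|u|<|v|$. The function $u/v$ is analytic off $K$, bounded by $1$, and has derivative $Q(V\,dA)$ at infinity. This proves the claim.

By mollification and (E), we may assume that $F$ is smooth. Put $\nu=\bar\partial F/\pi$ and $V=|\nu|/(|F|+\eta)$, with $\eta>0$. Testing (0.1) with $\nu/V$ gives
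$$|F'(\infty)|^2\le\gamma(K)\int(2|F|+\eta)|\nu|\,dA.$$
Let $\eta\to0$. □

*Proof of Proposition* 1.2. Fix $h\in L^2(\mu)$. Truncating $h$ and restricting $\mu$ to a large compact set change the quotient (0.1) arbitrarily little. So we may assume that $h$ is bounded and
$$\mu=\mu_0+\frac1\pi\sum_{j=1}^N\mathcal H^1|_{K_j},$$
where $K_0=\operatorname{supp}\mu_0,K_1,\dots,K_N$ are disjoint compact sets, and each $K_j$, $j\ge1$, lies in a $C^1$ graph.

Cover $K_j$ by a finite union $U_j$ of closed arcs of its graph. Take the $U_j$ disjoint from each other and from $K_0$, and put $U=\bigcup U_j$. Let $F=\mathcal C(h\mu)$ and $F_0=\mathcal C(h\mu_0)$. With $\varphi_\varepsilon$ a nonnegative radial mollifier supported in $B(0,\varepsilon)$, set
$$G_\varepsilon=F-F_0+F_0*\varphi_\varepsilon,\qquad\psi_\varepsilon=\min(1,\operatorname{dist}(\cdot,U)/\varepsilon).$$
We have $G_\varepsilon=F$ outside the $\varepsilon$-neighborhood of $K_0$. By linear growth, $F$ grows at most logarithmically near $U$. Thus, for small $\varepsilon$, the function $\psi_\varepsilon G_\varepsilon$ is continuous, equals $F$ near infinity, and satisfies
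$$\bar\partial(\psi_\varepsilon G_\varepsilon)=\pi(h\mu_0)*\varphi_\varepsilon+F\bar\partial\psi_\varepsilon.$$
We estimate the integral of Lemma 3.1 for this function.

The contribution near $K_0$ is at most $2\int|h|\,(|G_\varepsilon|*\varphi_\varepsilon)\,d\mu_0$. For $x\in K_0$ and $|z-x|\le\varepsilon$, comparison of the kernels gives
$$|G_\varepsilon(z)-\mathcal C_{\mu,\varepsilon}h(x)|\le C\sup|h|\int\frac{\varepsilon\,d\mu(y)}{(\varepsilon+|x-y|)^2}.$$
The right side is bounded, and it tends to zero $\mu_0$-almost everywhere. By (C), the upper limit of this contribution is at most
$$2\int|h|\,|\mathcal C_\mu h|\,d\mu_0\le\int(|h|^2+|\mathcal C_\mu h|^2)\,d\mu_0.$$

With $d=\operatorname{dist}(\cdot,U)$, the contribution near $U$ satisfies
$$\frac1{\pi\varepsilon^2}\int_{\{d<\varepsilon\}}d\,|F|^2\,dA\longrightarrow\frac1{2\pi}\int_U(|F^+|^2+|F^-|^2)\,d\mathcal H^1.$$
Indeed, in graph coordinates $z=\zeta(t)+i\varepsilon y$, we have $d/\varepsilon\to|y|/|\zeta'(t)|$ at interior points of the arcs, and the nontangential maximal function in (D) justifies dominated convergence.

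Now let $U$ decrease to $\bigcup_{j\ge1}K_j$. By (2.1), the last integral tends to
$$\frac1\pi\sum_{j\ge1}\int_{K_j}(|h|^2+|\mathcal C_\mu h|^2)\,d\mathcal H^1.$$
Lemma 3.1 and (E) give $|\int h\,d\mu|^2\le\gamma(E)(\|h\|_2^2+\|\mathcal C_\mu h\|_2^2)$. □

## 4. Approximation with a loss of a constant

Let $\sigma$ be a finite positive measure whose restriction to every $C^1$ graph is singular with respect to length. Let $\mathcal S$ be the linear space of those $g\in\mathcal A$ that are continuous outside some compact $\sigma$-null set.

PROPOSITION 4.1. *For every $f\in\mathcal O(E)$ there are $g_n\in\mathcal S$ with $\|g_n\|\le C\|f\|$ and $g_n\to f$ pointwise off $E$. The constant is absolute.*

We first find enough functions in $\mathcal S$.

LEMMA 4.2. *There is an absolute $c_0\in(0,1]$ such that, for every closed disc $B$, some $g\in\mathcal S\cap\mathcal O(E\cap B)$ satisfies $\|g\|\le1$ and $|g'(\infty)|\ge c_0\gamma(E\cap B)$.*

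*Proof.* Take $\mu$ on $K=E\cap B$ as in (B). By (E), on $\{\Theta_\mu>1/j\}$ we have $\mathcal H^1\le Cj\mu$. This set therefore has finite length and finite curvature, and it is rectifiable by (A). Linear growth also gives $\mu\ll\mathcal H^1$. Thus the restriction of $\mu$ to $\{\Theta_\mu>0\}$ is carried by countably many $C^1$ graphs and is singular with respect to $\sigma$.

Consequently there is a compact $K'\subset K$, with $\mu(K')\ge\mu(K)/4$, of one of two kinds:

(i) $\Theta_\mu=0$ on $K'$;

(ii) $K'$ lies in finitely many $C^1$ graphs and $\sigma(K')=0$.

The measure $\frac12\mu|_{K'}$ satisfies (1.1) on $K'$. Let $\nu$ be given by (B), and set $g=\mathcal C\nu$.

In case (i) we take $g$ continuous. Testing $\bar\partial g=\pi\nu$ on a bump function gives
$$\nu(B(x,r))\le Cr\operatorname*{osc}_{B(x,2r)}g=o(r).$$
So $\nu$ is diffuse, and it is admissible by (C). In case (ii), linear growth gives $\nu=h\mathcal H^1|_{K'}$ with $h$ bounded. The measure $\frac1\pi\mathcal H^1|_{K'}$ is admissible, and $g$ is continuous off $K'$. In both cases $g\in\mathcal S$. □

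We recall Vitushkin's localization. For $f\in\mathcal O(K)+\mathbb C$, write $\langle f,\varphi\rangle$ for the action of $\bar\partial f/\pi$ on a smooth function $\varphi$. For $\varphi\in C_c^\infty$, set
$$T_\varphi f=\tfrac1\pi\,\mathcal C(\varphi\bar\partial f)=\varphi f-\tfrac1\pi\,\mathcal C(f\bar\partial\varphi\,dA). \tag{4.1}$$
Suppose $\varphi$ is supported in a disc $B$ of radius $r$, with $|\varphi|+r|\nabla\varphi|\le C$. Then $T_\varphi f\in\mathcal O(K\cap B)$ and $(T_\varphi f)'(\infty)=\langle f,\varphi\rangle$. Hence
$$\|T_\varphi f\|\le C\|f\|_{L^\infty(B)},\qquad|\langle f,\varphi\rangle|\le C\|f\|\gamma(K\cap B). \tag{4.2}$$
For $f\in\mathcal O(K)$ and $z\notin K$, the maximum principle applied to $(f(\zeta)-f(z))/(\zeta-z)$ gives
$$|f(z)|\le\frac{2\|f\|\gamma(K)}{\operatorname{dist}(z,K)}. \tag{4.3}$$

LEMMA 4.3. *Let $B$ be a closed disc of radius $\delta$, and let $f\in\mathcal O(E\cap B)$ with $\|f\|\le1$. There is $g\in\mathcal S\cap\mathcal O(E\cap2B)$ with $\|g\|\le C$ and $f-g=O(|z|^{-3})$ at infinity.*

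*Proof.* We must match $\langle f,1\rangle$ and $\langle f,\zeta\rangle$. By separation of convex balanced sets in $\mathbb C^2$, it suffices to find, for each complex affine function $\ell$, a function $g\in\mathcal S\cap\mathcal O(E\cap2B)$ with
$$\|g\|\le C,\qquad|\langle f,\ell\rangle|\le C|\langle g,\ell\rangle|.$$
For constant $\ell$, use Lemma 4.2. So let $\ell(\zeta)=\zeta-b$.

Put $\eta=c_0/16$ and $r(z)=\eta\min(|z-b|,\delta)$. Choose a maximal family of points $z_i\in B\setminus\{b\}$ for which the discs $B(z_i,r(z_i)/10)$ are disjoint. Write
$$r_i=r(z_i),\quad d_i=|z_i-b|,\quad B_i=\overline{B}(z_i,r_i),\quad\gamma_i=\gamma(E\cap B_i)\le r_i,$$
and order the indices so that $d_i$ is nonincreasing.

The discs $\frac12B_i$ cover $B\setminus\{b\}$, and the discs $2B_i$ have bounded overlap. Boundedly many indices have $d_i\ge\delta$, and boundedly many have $d_i$ in any given dyadic interval. Hence
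$$\sum_{i>N}d_ir_i\le Cd_Nr_N. \tag{4.4}$$
Use a Whitney partition of unity subordinate to the $B_i$, and apply (4.2) to its products with $\ell/d_i$. The part left over in $B(b,t)$ contributes $O(t^2)$. We obtain
$$|\langle f,\ell\rangle|\le C\sum_id_i\gamma_i. \tag{4.5}$$

Let $g_i$ be given by Lemma 4.2 for $B_i$. Integrating (4.3) on $\partial(2B_i)$ gives
$$|\langle g_i,\zeta-z_i\rangle|\le8r_i\gamma_i\le\tfrac12c_0d_i\gamma_i.$$
After multiplying $g_i$ by a unimodular constant, we therefore have $\langle g_i,\ell\rangle\ge\frac12c_0d_i\gamma_i$. Bounded overlap and (4.3) give
$$\Big\|\sum_{i\le N}g_i\Big\|\le C+2\sum_{i\le N}\frac{\gamma_i}{r_i}.$$

Take $g=\sum_{i\le N}g_i$, where $N$ is the first index with $\sum_{i\le N}\gamma_i/r_i\ge1$. Then $\|g\|\le C$ and $\sum_{i\le N}d_i\gamma_i\ge d_Nr_N$. By (4.4), this partial sum dominates a fixed fraction of the sum in (4.5). If no such $N$ exists, take any $N$ for which the partial sum is at least half the total. □

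*Proof of Proposition* 4.1. Take a standard partition of unity at scale $\delta$, subordinate to discs $B(a_j,\delta)$ of bounded overlap. Then $f=\sum f_j$, where $f_j=T_{\varphi_j}f$ and only the discs meeting $E$ contribute. Choose $g_j$ for $f_j$ by Lemma 4.3. The maximum principle gives
$$|f_j(z)-g_j(z)|\le C\|f\|\min\big(1,\delta^3|z-a_j|^{-3}\big).$$
Summing, $|f-\sum g_j|\le C\|f\|\min(1,\delta/\operatorname{dist}(z,E))$. Let $\delta\to0$. □

## 5. Removing the constant

Let $\rho$ be a finitely supported complex measure in $\mathbb C\setminus E$, and set
$$M=\sup\Big\{\Big|\int g\,d\rho\Big|:\ g\in\mathcal A,\ \|g\|\le1\Big\}.$$

PROPOSITION 5.1. *If $f\in\mathcal O(E)$ and $\|f\|\le1$, then $|\int f\,d\rho|\le M$.*

This implies Theorem 0.2. By Hahn–Banach separation, it places $f$ in the closure of the unit ball of $\mathcal A$ for pointwise convergence off $E$. Choose a sequence converging on a countable dense subset, and apply Montel's theorem.

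5.1. *The dual measure.* Let $\Delta$ be a closed disc containing $E\cup\operatorname{supp}\rho$ in its interior. By the maximum principle, $\mathcal A$ embeds isometrically in $L^\infty(\Delta)$. Extend $g\mapsto\int g\,d\rho$ from $\mathcal A$ to a functional $\Lambda$ on $L^\infty(\Delta)$ of norm $M$. For $g\in L^\infty(\Delta)$, define a measure $n_g$ on $\Delta$ by
$$\int\varphi\,dn_g=\Lambda(\varphi g),\qquad\varphi\in C(\Delta).$$
Represent $\Lambda$ by a measure on the spectrum of $L^\infty(\Delta)$, and let $\lambda$ be the projection of its variation to $\Delta$. Then
$$\lambda(\Delta)=M,\qquad|n_g|\le\|g\|\lambda. \tag{5.1}$$

Put $w=\mathcal C(n_1-\rho)$. For $F$ in the algebra $\mathcal B=\mathcal O(E)+\mathbb C$, define the distribution
$$m_F=\tfrac1\pi\bar\partial(Fw)+F\rho.$$
On any open set where $F$ is analytic, $m_F=Fn_1$.

LEMMA 5.2. *We have $w=0$ almost everywhere on $E$, and $m_g=n_g$ for $g\in\mathcal A+\mathbb C$.*

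*Proof.* Area on $E$ is admissible. If $h$ is bounded and supported on $E$, then $\mathcal C(h\,dA)$ is a continuous element of $\mathcal A$. It is therefore annihilated by $n_1-\rho$. Fubini's theorem gives $\int hw\,dA=0$.

Let $g=\mathcal C\nu\in\mathcal A$ and $\varphi\in C_c^\infty$. By (4.1), $T_\varphi g=\mathcal C(\varphi\nu)$ belongs to $\mathcal A$. So $\Lambda(T_\varphi g)=\int T_\varphi g\,d\rho$. Since $\mathcal C(g\bar\partial\varphi\,dA)$ is continuous, this reads
$$\int\varphi\,d(n_g-g\rho)=\frac1\pi\int\mathcal C(g\bar\partial\varphi\,dA)\,d(n_1-\rho)=-\frac1\pi\int gw\,\bar\partial\varphi\,dA.$$
Thus $m_g=n_g$. For constants this follows from the definition of $w$. □

Among the Borel sets $\Sigma\subset E$ that lie in countably many $C^1$ graphs and satisfy $\lambda|_\Sigma\ll\mathcal H^1$, choose one with $\lambda(\Sigma)$ maximal. Set $\sigma=\lambda|_{E\setminus\Sigma}$. By maximality, $\sigma$ satisfies the hypothesis of Section 4.

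Suppose $F_n,F\in\mathcal B$, the norms $\|F_n\|$ are bounded, and $F_n\to F$ pointwise off $E$. Since $w=0$ on $E$, we have $m_{F_n}\to m_F$ as distributions. Proposition 4.1, Lemma 5.2 and (5.1) now show that every $m_F$ is a measure, with
$$m_F=D(F)\lambda,\qquad|D(F)|\le C\|F\|\quad\lambda\text{-a.e.} \tag{5.2}$$
Under the convergence just described, $D(F_n)\to D(F)$ weak-* in $L^\infty(\lambda)$. Moreover,
$$|D(g)|\le\|g\|\quad\text{for }g\in\mathcal A+\mathbb C. \tag{5.3}$$

Fix $f$ as in Proposition 5.1. Since $fw=O(|z|^{-2})$, the measure $m_f-f\rho$ has total mass zero. Hence
$$\int f\,d\rho=\int D(f)\,d\lambda.$$
It suffices to prove that $|D(f)|\le1$ $\lambda$-almost everywhere. Off $E$ this follows from $D(f)=fD(1)$. It remains to treat $E\setminus\Sigma$ and $\Sigma$.

5.2. *Away from the curves.* We first show that continuous factors can be taken out of $D$.

LEMMA 5.3. *If $F,g\in\mathcal B$ and $g$ is continuous on an open set $U$, then $D(gF)=gD(F)$ $\lambda$-almost everywhere on $U$.*

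*Proof.* Let $B$ be an open disc, and let $\varphi$ be a bump function supported in $2B$ and equal to $1$ on $B$. For $H\in\mathcal B$, the function $H-T_\varphi H$ is analytic in $B$. So on $B$,
$$m_H=m_{T_\varphi H}+(H-T_\varphi H)n_1.$$
By (4.2) and (5.2), $|D(H)|\le C\|H\|_{L^\infty(2B)}$ almost everywhere on $B$.

Apply this to $H=(g-g(x))F$, where $x$ is the center of $B$ and $2B\subset U$. We get
$$|D(gF)-gD(F)|\le C\|F\|\operatorname*{osc}_{2B}g\quad\text{a.e. on }B.$$
Cover $U$ by countably many discs on which this oscillation is arbitrarily small. □

Take $g_n\in\mathcal S$ approximating $f$ as in Proposition 4.1. By continuity, each $g_n$ is defined $\sigma$-almost everywhere and is bounded there by $C$. Passing to a subsequence, assume $g_n\to G$ weak-* in $L^\infty(\sigma)$.

Lemma 5.3 gives $D(g_nF)=g_nD(F)$ $\sigma$-almost everywhere, for every $F\in\mathcal B$. In the limit, $D(fF)=GD(F)$. By induction,
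$$D(f^N)=G^ND(1)\qquad\sigma\text{-a.e.},\quad N\ge1.$$
By (5.2), the left side is bounded independently of $N$. Hence $|G|\le1$ wherever $D(1)\ne0$. Taking $N=1$ and using (5.3), we obtain $|D(f)|\le1$ $\sigma$-almost everywhere.

5.3. *On the curves.* Here a function has two boundary values, and we need elements of $\mathcal A+\mathbb C$ for which they are nearly independent. The duality argument in the next proof is of the type used by Davie and Øksendal [8].

LEMMA 5.4. *For $0<\varepsilon<1$ there is $L>0$ with the following property. Let $K$ be a compact set of positive length in an $L$-Lipschitz graph. There are a set $K_1\subset K$ of positive length and a countable family $\mathcal G$ in the unit ball of $\mathcal O(K)+\mathbb C$ such that, at each $x\in K_1$, all $g\in\mathcal G$ have nontangential limits $g^\pm(x)$ and*
$$\sup_{g\in\mathcal G}|g^+(x)p-g^-(x)q|\ge(1-\varepsilon)(|p|+|q|)\qquad(p,q\in\mathbb C). \tag{5.4}$$

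*Proof.* Use the notation of (D), and let $J\subset\mathbb R$ parametrize $K$. For real $h$ we have $\operatorname{Im}u^\pm=\pm\pi h+Ph$, where $P$ is the singular integral with kernel
$$\operatorname{Im}\frac{1+ia'(t)}{(t-s)+i(a(t)-a(s))}.$$
Expand this kernel in Calderón commutators. Every term of the imaginary part contains a factor $a'(t)$ or $(a(t)-a(s))/(t-s)$. So for small $L$, the transpose $P^t$ has weak $(1,1)$ norm at most $CL$.

Fix a small $\delta>0$ and take $CL\le\delta^2$. For $0\le h\le\mathbf 1_J$ and real $\varphi\in L^1\cap L^2$, put
$$\Psi(h,\varphi)=\int h-\int\varphi\,Ph+\delta\|\varphi\|_1.$$
For each $\varphi$,
$$\max_h\Psi=\int_J(1-P^t\varphi)_++\delta\|\varphi\|_1\ge(1-\delta)\Big(|J|-\frac{CL}\delta\|\varphi\|_1\Big)+\delta\|\varphi\|_1\ge(1-\delta)|J|.$$
The set of allowed $h$ is convex and weakly compact in $L^2$. The function $\Psi$ is affine and weakly continuous in $h$, and convex in $\varphi$. The minimax theorem therefore gives one $h$ with $\Psi(h,\varphi)\ge(1-\delta)|J|$ for all $\varphi$. This forces
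$$|Ph|\le\delta\ \text{ a.e.},\qquad\int h\ge(1-\delta)|J|.$$

The corresponding $u$ is analytic off $K$. By the maximum principle in the two Hardy spaces, $|\operatorname{Im}u|\le\pi+\delta$. On a set $K_1\subset K$ of positive length we have $h\ge1-\delta$, and hence $\pm\operatorname{Im}u^\pm\ge\pi-5\delta$.

Let $S$ be the strip $\{|\operatorname{Im}z|<\pi+2\delta\}$. For $\delta$ small and $x\in K_1$, the hyperbolic distance in $S$ between $u^+(x)$ and $u^-(x)$ exceeds the hyperbolic diameter of $(1-\varepsilon)\overline{\mathbb D}$ in $\mathbb D$. These two points can therefore be sent to any two points of $(1-\varepsilon)\overline{\mathbb D}$ by an analytic map $S\to\mathbb D$. Take $\mathcal G=\{\psi\circ u\}$, where $\psi$ runs over a countable family of analytic maps $S\to\mathbb D$ that is dense for locally uniform convergence. □

Suppose that $|D(f)|>(1-\varepsilon)^{-1}$ on a subset of $\Sigma$ of positive $\lambda$-measure. A short piece of a $C^1$ graph has arbitrarily small slope after rotation. So this subset contains a compact set $K$ as in Lemma 5.4, up to rotation, on which $\theta=d\lambda/d\mathcal H^1$ is positive almost everywhere. By (C) and (E), $\mathcal G\subset\mathcal A+\mathbb C$.

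For $F\in\mathcal B$ we have $Fw=\mathcal C(m_F-F\rho)$. By the differentiation theorem on the graph, almost every $x\in K_1$ satisfies the hypotheses of Lemma 2.1 for all the measures $m_F-F\rho$ with $F\in\{1,f\}\cup\mathcal G$. Fix such a point, with $\theta(x)>0$ and with (5.3) valid at $x$ for all $g\in\mathcal G$. In $L^1(\mathbb D)$,
$$(Fw)(x+rz)=c_F(r)-i\pi\bar\tau\,\theta(x)D(F)(x)\,s(z)+o(1). \tag{5.5}$$
For $g\in\mathcal G$, the functions $g(x+rz)$ converge boundedly to $g^\pm(x)$ on the two half-discs.

The constants $c_1(r)$ stay bounded as $r\to0$. Otherwise, along a sequence with $|c_1(r)|\to\infty$, we would have $w(x+rz)/c_1(r)\to1$ in $L^1(\mathbb D)$. Dividing (5.5) for $F=g$ by $c_1(r)$ would then give $g^+(x)=g^-(x)$ for all $g\in\mathcal G$, contrary to (5.4).

Since $|fw|\le|w|$, the constants $c_f(r)$ are bounded too. Along a suitable sequence, the blow-ups of $w$ and $fw$ converge to constants $w^\pm$ and $W^\pm$ on the half-discs, with $|W^\pm|\le|w^\pm|$. Those of $gw$ converge to $g^\pm(x)w^\pm$. Comparing the jumps in (5.5) and using (5.3), we get
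$$|g^+(x)w^+-g^-(x)w^-|=2\pi\theta(x)|D(g)(x)|\le2\pi\theta(x)\qquad(g\in\mathcal G).$$
By (5.4), $|w^+|+|w^-|\le2\pi\theta(x)/(1-\varepsilon)$. Therefore
$$2\pi\theta(x)|D(f)(x)|=|W^+-W^-|\le|w^+|+|w^-|\le\frac{2\pi\theta(x)}{1-\varepsilon}.$$
This contradicts the choice of $K$. Hence $|D(f)|\le1$ almost everywhere on $\Sigma$, which completes the proofs of Proposition 5.1 and Theorem 0.2. □
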